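\documentclass{amsart}
\usepackage{parskip}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\title[Exact Lagrangians and stable overtwistedness]{Closed exact Lagrangians in symplectisations and stable overtwistedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Symplectisations of overtwisted contact manifolds are known to contain closed exact Lagrangians. We prove a stable converse. If the symplectisation $SY$ of a contact three-manifold contains any closed exact Lagrangian, then $Y\times\CC^2$ is overtwisted. For closed $Y$ of arbitrary dimension, $Y\times\CC^k$ is overtwisted for some $k$ if and only if $SY\times\CC^k$ contains an exact Lagrangian torus for some $k$. It follows that Gromov's non-existence theorem holds in the symplectisation of every closed contact three-manifold that is universally tight or weakly fillable.
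\end{abstract}
\maketitle

\section{Introduction}

Gromov proved that a closed exact Lagrangian cannot be displaced by a Hamiltonian isotopy, provided that the ambient symplectic manifold is geometrically bounded \cite{Gromov}. This proviso is what makes the moduli spaces in his proof compact. It does not tell us in which manifolds the conclusion is true.

The basic test case is the symplectisation $SY$ of a contact manifold. Translation displaces every closed exact Lagrangian in $SY$, so here Gromov's conclusion amounts to saying that there are none. This is so when $Y$ bounds a Liouville domain. On the other hand, Muller found a Lagrangian sphere in a six-dimensional symplectisation \cite{Muller}, and Murphy constructed closed exact Lagrangians in the symplectisations of overtwisted manifolds of dimension at least five \cite{Murphy:Closed}. Dimitroglou Rizell then constructed exact tori and Klein bottles in the symplectisation of every overtwisted three-manifold, and asked whether a tight manifold can have the same property \cite{DR}.

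These constructions start from an overtwisted object and end with a Lagrangian. Here we go in the opposite direction, and build an overtwisted disc from a closed exact Lagrangian about whose origin nothing is assumed.

The disc will lie in a product $(Y\times\CC^k,\ker(\alpha+\lambda_0))$, where $\lambda_0=\frac12\sum_i(x_i\,dy_i-y_i\,dx_i)$. We call $(Y,\alpha)$ {\bf stably overtwisted} if this product is overtwisted in the sense of Borman--Eliashberg--Murphy \cite{BEM} for some $k$, and {\bf stably tight} otherwise. The relevance of these products was discovered by Niederkr\"uger--Presas \cite{NP}, and Casals--Murphy--Presas proved that they are overtwisted whenever $Y$ is \cite{CMP}. All Lagrangians below are embedded and connected.

\subsection{First result: Contact three-manifolds}

In dimension three we need no assumption on the Lagrangian. It may be non-orientable, and it may have any Maslov class and lie in any homotopy class.

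\begin{thm}
\label{thm:three}
Let $Y$ be a contact three-manifold whose symplectisation contains a closed exact Lagrangian. Then $Y\times\CC^2$ is overtwisted.

Assume moreover that $Y$ is closed and connected, and let $Y_{ot}$ be the same manifold with the overtwisted contact structure in the same homotopy class. Then $Y\times\CC^2$ is contactomorphic to $Y_{ot}\times\CC^2$, and $SY\times\CC^2$ is exact symplectomorphic to $SY_{ot}\times\CC^2$.
\end{thm}

Up to a factor $\CC^2$, the symplectisations treated in \cite{DR} are thus the only symplectisations of closed three-manifolds in which Gromov's theorem fails. This gives the theorem in settings where neither a strong filling nor any control of the Reeb dynamics is assumed.

\begin{cor}
\label{cor:rigid}
Let $Y$ be a closed connected contact three-manifold.
\begin{enumerate}
\item $Y$ is universally tight if and only if no finite cover of $Y$ has a closed exact Lagrangian in its symplectisation.
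\item If $Y$ is weakly fillable, then $SY$ contains no closed exact Lagrangian.
\end{enumerate}
\end{cor}
\begin{proof}
(1): If the universal cover $\widetilde Y$ is overtwisted, then so is a finite cover, since three-manifold groups are residually finite. Theorem \ref{thm:known}(3) below applies to this cover.

For the converse it suffices, by Theorem \ref{thm:three}, to show that a universally tight $Y$ is stably tight. An overtwisted disc in $Y\times\CC^k$ would lift to $K\times\CC^k$ for a compact $K\subset\widetilde Y$. By geometrisation we may take $K$ to be a three-sphere with finitely many balls removed, and we may take its boundary to be convex. Since $K$ is tight, it embeds into the standard $S^3$ \cite{Colin,Eliashberg:Twenty}. Radial projection embeds $S^3\times\CC^k$ into the standard $S^{2k+3}$, which is tight \cite{BEM,Niederkrueger}. This is a contradiction.

(2): Again we show that $Y$ is stably tight. Let $M$ be a closed weakly fillable contact manifold. Pull back a Bourgeois structure on $M\times T^2$ along a branched cover $\Sigma\to T^2$. Gironella showed that the resulting contact manifold $M\times\Sigma$ is weakly fillable \cite{Gironella}. For any given $R$ it contains $M\times D^2(R)\subset M\times\CC$, provided that the cover has a branch point of large enough order \cite{NP,Gironella}. After $k$ such steps, any given compact subset of $Y\times\CC^k$ is embedded in a closed weakly fillable manifold. The latter is tight by \cite{SSZ}.
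\end{proof}

\subsection{Second result: A characterisation in all dimensions}

Call a closed Lagrangian $\iota\colon L\to X$ {\bf admissible} if there is a regular covering $\pi\colon\widehat L\to L$ such that:
\begin{itemize}
\item the deck group is left-orderable (it may be trivial);
\item $\iota\circ\pi$ is null-homotopic; and
\item the stable Gauss map $\widehat L\to U/O$ is null-homotopic, for the trivialisation of $(\iota\circ\pi)^*TX$ given by some null-homotopy of $\iota\circ\pi$.
\end{itemize}
The last two conditions are automatic when $\widehat L$ is contractible. Hence every Lagrangian torus is admissible, as is every aspherical Lagrangian with left-orderable fundamental group. So is every null-homotopic Lagrangian with trivial stable Gauss map.

\begin{thm}
\label{thm:all}
The following are equivalent for a closed connected contact manifold $Y$ of dimension at least three.
\begin{enumerate}
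\item $Y$ is stably overtwisted.
\item For some $k\ge0$, there is an exact Lagrangian torus in $SY\times\CC^k$.
\item For some $k\ge0$, there is an admissible closed exact Lagrangian in $SY\times\CC^k$.
\item For some $k\ge0$ and some overtwisted $Y'$, the manifolds $SY\times\CC^k$ and $SY'\times\CC^k$ are symplectomorphic.
\end{enumerate}
\end{thm}

The proof also applies outside the setting of symplectisations. For admissible Lagrangians, it replaces the assumption at infinity in Gromov's theorem by a tightness assumption.

\begin{cor}
\label{cor:general}
Let $(X,d\lambda)$ be any exact symplectic manifold whose contactisation $(X\times\RR,dz+\lambda)$ is stably tight. Then no admissible closed exact Lagrangian in $X$ can be displaced by a Hamiltonian isotopy.
\end{cor}

\begin{rmk}
Our conclusions concern $Y\times\CC^k$. We do not claim that $Y$ itself is overtwisted, so it is the stable form of the question from \cite{DR} that is answered here. It is also predicted in \cite{DR} that a closed exact Lagrangian in $SY$ forces the contact homology of $Y$ to vanish. Theorems \ref{thm:three} and \ref{thm:all} are geometric counterparts of this prediction, but we do not prove the algebraic statement.
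\end{rmk}

\begin{quest}
Can left-orderability be removed from the definition of admissibility in Theorem \ref{thm:all}?
\end{quest}

\subsection{The idea behind the proofs}

Both theorems rest on the following correspondence, which holds for all closed exact Lagrangians. It involves Niederkr\"uger's plastikstufe \cite{Niederkrueger}, a family of overtwisted two-discs parametrised by a closed manifold called the core.

\begin{thm}
\label{thm:plastik}
Let $Y$ be a contact manifold.
\begin{enumerate}
\item If $L\subset SY$ is a closed exact Lagrangian, then $Y\times\CC^2$ contains a plastikstufe with core $L$.
\item If $Y$ contains a plastikstufe with core $Q$, then $SY$ contains an exact Lagrangian diffeomorphic to $T^2\times Q$.
\end{enumerate}
\end{thm}

Part (2) is a direct consequence of \cite{DR}. For Part (1), note that $Y\times\CC^2$ contains $SY\times S^3$, and that the standard $S^3$ contains an \emph{immersed} overtwisted disc. The product of this disc with $L$ is close to being an immersed plastikstufe. We remove its self-intersections by placing different translates of $L$ over different sheets of the disc. The error that this causes in the contact form is a multiple of $\lambda|_L$. When $L$ is exact, it is cancelled by a contact flow of the disc.

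It remains to pass from a plastikstufe to an overtwisted disc. For small plastikstufes with spherical core and trivial rotation this was done in \cite{MNPS,CMP}, and toric cores were treated by Adachi \cite{Adachi} and Chiang--Niederkr\"uger \cite{CN}. We extend the unwrapping of a toric core from \cite{CN} to covers with left-orderable deck group, and then adapt the construction of loose charts from \cite{MNPS}. A statement for arbitrary cores appears in work of Huang \cite{Huang}. We do not rely on it, and for inadmissible Lagrangians we claim only Theorem \ref{thm:plastik}.

Displaceable exact Lagrangians have previously been used to produce flexibility of a different kind, namely Legendrians with vanishing Shelukhin--Chekanov--Hofer distance; see \cite{Cant} and the discussion in \cite{dPN}.

\section{Prerequisites}

\subsection{Symplectisations and products}
\label{sec:products}

The {\bf symplectisation} of $(Y,\alpha)$ is $SY=\RR_\tau\times Y$ with the Liouville form $\lambda=e^\tau\alpha$. For $c>0$ we write $c\cdot(\tau,y)=(\tau+\log c,y)$. Since $\lambda$ has no $d\tau$-component,
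\begin{equation}
\label{eq:scale}
(c\cdot\iota)^*\lambda=c\,\iota^*\lambda
\end{equation}
for any map $\iota$ into $SY$ and any positive \emph{function} $c$ on its domain.

We give $Y\times\CC^k$ the contact form $\alpha+\lambda_0$, and $Y\times T^*Q$ the contact form $\alpha+p\,dq$. A change from $\alpha$ to $g\alpha$ is compensated by rescaling $\CC^k$ by $\sqrt g$, or $p$ by $g$. Hence a contact embedding of $Y$ induces contact embeddings of these products. The same rescalings give identifications
$$S(Y\times\CC^k)=SY\times\CC^k,\qquad S(Y\times T^*Q)=SY\times T^*Q$$
that preserve the Liouville forms. With $\alpha_{st}=\lambda_0|_{S^3}$, there is an open contact embedding
\begin{equation}
\label{eq:join}
(SY\times S^3,\lambda+\alpha_{st})\hookrightarrow Y\times\CC^2,\qquad(\tau,y,v)\mapsto(y,e^{-\tau/2}v).
\end{equation}

Suppose that the Reeb flow $\phi^t_{R_\alpha}$ is complete. For any function $g$ on $\CC^k$, the map $(y,w)\mapsto(\phi^{g(w)}_{R_\alpha}(y),w)$ pulls $\alpha+\lambda_0$ back to $\alpha+\lambda_0+dg$. In this case $Y\times\CC^k$ is therefore contactomorphic to $Y\times T^*\RR^k$, and the translations of $\CC^k$ lift to contactomorphisms of $Y\times\CC^k$. The Reeb flow of $Y\times\CC^k$ is again complete.

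For a Riemannian manifold $Q$ we write $D^*_\delta Q=\{|p|\le\delta\}\subset T^*Q$.

\subsection{Overtwisted contact manifolds}

We use the following known results.

\begin{thm}
\label{thm:known}
\leavevmode
\begin{enumerate}
\item {\rm \cite[Theorem 1.1]{CMP}} A connected contact manifold of dimension $2j+3\ge5$ is overtwisted if and only if it contains $O\times\CC^j$, where $O$ is $\RR^3$ with an overtwisted contact structure. This holds if and only if its standard Legendrian unknot is loose.
\item {\rm \cite{CMP,CN}, \cite[Theorem 1.2]{dPN}} If $M$ is an overtwisted three-manifold, then $M\times T^*\RR^j$ is overtwisted.
\item {\rm \cite[Theorem 1.1]{DR}} The symplectisation of an overtwisted three-manifold contains an exact Lagrangian torus.
\item {\rm \cite[Theorems 1.1 and 1.2]{BEM}} An almost contact structure that is genuine near a closed set is homotopic, relative to this set, to a contact structure. Suppose that two contact structures on a compact connected manifold agree near the boundary and near an overtwisted disc, and are homotopic as almost contact structures relative to these subsets. Then they are isotopic relative to the boundary.
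\end{enumerate}
\end{thm}

By (1), the product of an overtwisted manifold with $\CC$ is overtwisted.

Let $(r,\theta,z)$ be cylindrical coordinates on $\RR^3$ and put $\rho=r^2$. Our three-dimensional model is
$$\alpha_{ot}=\cos\rho\,dz+\sin\rho\,d\theta,\qquad B=\{\rho\le5\pi/4,\ |z|\le1\}.$$
It differs from the usual model by a radial reparametrisation, so every overtwisted three-manifold contains a neighbourhood of the disc $D_{ot}=\{\rho\le\pi,\ z=0\}$. The next lemma says that $B$ can be flattened onto $D_{ot}$ without ever expanding the contact form.

\begin{lma}
\label{lma:flatten}
There are embeddings $\varphi_t\colon B\to B\cap\{|z|\le e^{-t}\}$, $t\ge0$, with $\varphi_0=\mathrm{id}$ and
$$\varphi_t^*\alpha_{ot}=g_t\,\alpha_{ot},\qquad 0<g_t\le1.$$
Every neighbourhood of $D_{ot}$ contains $\varphi_t(B)$ for $t$ large.
\end{lma}
\begin{proof}
The vector field $Z=-z\,\partial_z-\sin\rho\cos\rho\,\partial_\rho$ is smooth, also along the axis. We compute
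\begin{align*}
d(\alpha_{ot}(Z))&=-\cos\rho\,dz+z\sin\rho\,d\rho,\\
\iota_Zd\alpha_{ot}&=\sin^2\rho\cos\rho\,dz-\sin\rho\cos^2\rho\,d\theta-z\sin\rho\,d\rho,
\end{align*}
so that $\mathcal L_Z\alpha_{ot}=-\cos^2\rho\cdot\alpha_{ot}$. The $\rho$-component of $Z$ vanishes at $\rho=\pi$ and is negative for $\pi<\rho\le5\pi/4$. Let $\varphi_t$ be the flow of $Z$.
\end{proof}

In particular, $B$ embeds into every overtwisted three-manifold. We say that a contact manifold contains a {\bf plastikstufe with core $Q$}, for a closed manifold $Q$, if it admits a codimension zero contact embedding of $(B\times D^*_\delta Q,\alpha_{ot}+p\,dq)$ for some $\delta>0$. By Lemma \ref{lma:flatten} this agrees with the definition in \cite{CMP}.

\subsection{Loose Legendrians and the standard unknot}
\label{sec:loose}

A {\bf loose chart} in the sense of Murphy \cite{Murphy:Loose} is the product of a stabilised arc in a three-dimensional Darboux box with the zero section in a neighbourhood $\{|q|,|p|\le R\}\subset T^*\RR^j$. The action of the zig-zag is required to be small compared to $R^2$. A Legendrian is {\bf loose} if it meets some open set in such a chart.

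\begin{lma}
\label{lma:zigzag}
Let $a$ be a properly embedded Legendrian arc with overtwisted complement in a connected three-manifold $O$ with a contact form. Given $\delta>0$ and a closed Riemannian ball $Q_0$, there is a compactly supported Legendrian isotopy from $a$ to an arc $a'$ such that $a'\times Q_0\subset O\times D^*_\delta Q_0$ has a loose chart.
\end{lma}
\begin{proof}
Sliding $a$ over an overtwisted disc makes it stabilised \cite[Theorem 2.1]{MNPS}. Then shrink the zig-zag inside its Darboux box, until its action is small compared to $\delta$ and the size of $Q_0$.
\end{proof}

Let $\Delta$ be a compact embedded Legendrian disc, with a standard neighbourhood in $J^1\Delta$. Let $F\colon\Delta\to[0,\infty)$ have $0$ as a regular value, with $F^{-1}(0)=\partial\Delta$. For small $\epsilon>0$, the graphs of $\pm\epsilon F^{3/2}$ form the front of a Legendrian sphere, which we call a {\bf double} of $\Delta$. Every double is a standard Legendrian unknot. Indeed, $\Delta$ can be shrunk inside itself into a Darboux chart, and the set of possible functions $F$ is convex.

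\section{Proof of Theorem \ref{thm:plastik}}

We first need an overtwisted manifold that immerses into the standard sphere in such a way that a single function separates its sheets.

\begin{lma}
\label{lma:immersion}
There exist an open overtwisted three-manifold $V$, a contact immersion $j\colon V\to(S^3,\ker\alpha_{st})$, and a smooth function $\ell\colon V\to\RR$, such that $|\ell(b)-\ell(b')|\ge1$ whenever $b\ne b'$ and $j(b)=j(b')$.
\end{lma}
\begin{proof}
Consider the three Legendrian unknots with ${\tt tb}=-3$ and ${\tt rot}=-2,0,2$. The complements of their standard neighbourhoods are tight solid tori with the same convex boundary, distinguished by their relative Euler classes. Only two tight structures on this solid torus are universally tight \cite[Proposition 5.1]{Honda}. Hence $S^3$ contains an open solid torus $\RR/\ZZ\times\RR^2$ whose universal cover $V=\RR\times\RR^2$ is overtwisted. Let $j$ be the covering map and $\ell$ the first coordinate.
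\end{proof}

\subsection{From a Lagrangian to a plastikstufe}
\label{sec:construction}

Fix a contact embedding $B\subset V$. Let $\iota\colon U\to SY$ be a Weinstein neighbourhood of $L$, where $U\subset T^*L$ is a closed disc bundle. Since $L$ is exact,
$$\iota^*\lambda=p\,dq+df$$
for a function $f\colon U\to\RR$. Choose $C>1$ larger than the ratio between the maximum and the minimum of $e^\tau$ on $\iota(U)$, and put $h=C^{\ell}\colon V\to(0,\infty)$.

\emph{Step 1 (Separate the sheets):} For $\epsilon>0$ consider
$$\Psi\colon V\times U\to SY\times S^3,\qquad\Psi(b,v)=\big(\epsilon h(b)\cdot\iota(v),\,j(b)\big).$$
This is a local diffeomorphism, since both $j$ and $\iota$ are. It is also injective. If $\Psi(b,v)=\Psi(b',v')$, then $j(b)=j(b')$ and $C^{-1}<h(b)/h(b')<C$. Thus $|\ell(b)-\ell(b')|<1$, which gives $b=b'$, and then $v=v'$. By \eqref{eq:scale},
\begin{equation}
\label{eq:psi}
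\Psi^*(\lambda+\alpha_{st})=j^*\alpha_{st}+\epsilon h\,(p\,dq+df).
\end{equation}

\emph{Step 2 (Cancel the term $df$):} Let $\psi^t$ be the local contact flow on $V$ whose Hamiltonian with respect to $j^*\alpha_{st}$ is $-h$. Take $\epsilon$ so small that this flow is defined on $B$ for $|t|\le\epsilon\max|f|$. Then
$$\Theta\colon B\times U\to V\times U,\qquad\Theta(b,v)=\big(\psi^{\epsilon f(v)}(b),v\big)$$
is an embedding. Each $\psi^t$ preserves the contact structure, so
\begin{equation}
\label{eq:theta}
\Theta^*j^*\alpha_{st}=G\,\alpha_{ot}-\epsilon\,(h\circ\Theta)\,df
\end{equation}
for a nowhere vanishing function $G$ on $B\times U$. By \eqref{eq:psi} and \eqref{eq:theta}, the embedding $\Phi=\Psi\circ\Theta$ satisfies
$$\Phi^*(\lambda+\alpha_{st})=G\,(\alpha_{ot}+\kappa\,p\,dq),\qquad\kappa=\epsilon\,(h\circ\Theta)/G.$$

\emph{Step 3 (Rescale the fibres):} The map $(b,q,p)\mapsto(b,q,\kappa p)$ pulls $\alpha_{ot}+p\,dq$ back to $\alpha_{ot}+\kappa\,p\,dq$. It fixes the compact set $B\times L=\{p=0\}$ pointwise, and its differential is invertible there. It is thus a diffeomorphism between neighbourhoods of this set. Composing its inverse with $\Phi$ and with \eqref{eq:join}, we obtain a contact embedding of $B\times D^*_\delta L$ into $Y\times\CC^2$ for some $\delta>0$. This proves Part (1).

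\subsection{From a plastikstufe to a Lagrangian}

Let $T\subset S(\operatorname{int}B)$ be an exact Lagrangian torus, as given by Theorem \ref{thm:known}(3). Its product with the zero section is an exact Lagrangian in
$$S(\operatorname{int}B)\times T^*Q=S(\operatorname{int}B\times T^*Q).$$
It lies over $\{p=0\}$, and hence in the symplectisation of the plastikstufe. This proves Part (2). \qed

\section{Proof of Theorem \ref{thm:three}}

The number $\delta$ produced above is small, whereas Theorem \ref{thm:known}(2) calls for a large region. We gain the missing room by passing to a cover of the core.

\subsection{Unwrapping the core}

The point of the following proposition is that the loss of thickness does not depend on $N$.

\begin{prp}
\label{prp:unwrap}
Let $\pi\colon\widehat L\to L$ be a regular Riemannian covering of a closed manifold, with left-orderable deck group. For every compact domain $N\subset\widehat L$ and every $\delta>0$, there is a contact embedding
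$$B\times D^*_\delta N\hookrightarrow B\times D^*_{2\delta}L.$$
It is homotopic through contact immersions to the map induced by $\pi$.
\end{prp}
\begin{proof}
We start with a function that separates the sheets of $\pi|_N$; compare with \cite{Farrell}. For a deck transformation $\gamma$, declare that $x<\gamma x$ if $\gamma$ is positive. The positive elements form a semigroup that contains exactly one of $\gamma^{\pm1}$ for each $\gamma\ne1$, so this is a total order on each fibre of $\pi$. Choose a compactly supported function $\beta\ge0$ on $\widehat L$ that is positive on $N$, and put
$$u(x)=\sum_{x'\le x}\beta(x')=\sum_{\gamma\ge1}\beta(\gamma^{-1}x).$$
The sum is locally finite, so $u$ is smooth. Distinct points $x,x'\in N$ in the same fibre satisfy $|u(x)-u(x')|\ge\mu$, where $\mu=\min_N\beta>0$.

Choose $\sigma>0$ with $\sigma|u|\le1/2$ and $\sigma|du|\le\delta$ on $N$. Then choose $t$ with $2e^{-t}<\min(1,\sigma\mu)$. Identifying $T^*_x\widehat L$ with $T^*_{\pi(x)}L$, define
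\begin{gather*}
W_\sigma\colon\big(B\cap\{|z|\le e^{-t}\}\big)\times D^*_\delta N\to B\times D^*_{2\delta}L,\\
(\rho,\theta,z,x,p)\mapsto\big(\rho,\,\theta,\,z+\sigma u(x),\,\pi(x),\,p-\sigma\cos\rho\,du_x\big).
\end{gather*}
This map preserves $\alpha_{ot}+p\,dq$. If two points have the same image, then $\pi(x)=\pi(x')$ and $\sigma|u(x)-u(x')|\le2e^{-t}<\sigma\mu$. Hence $x=x'$, and the two points coincide.

The sought embedding is the composition of $W_\sigma$ with the contact embedding
$$(b,x,p)\mapsto\big(\varphi_t(b),\,x,\,g_t(b)p\big)$$
given by Lemma \ref{lma:flatten}. The latter takes $B\times D^*_\delta N$ into the domain of $W_\sigma$, because $g_t\le1$. For the homotopy, first let $\sigma$ and then $t$ decrease to zero.
\end{proof}

\subsection{Overtwistedness of the product}

\begin{prp}
\label{prp:curvature}
Let $Y$ be a contact manifold of dimension $2n-1$, and let $L\subset SY$ be a closed exact Lagrangian. If $L$ has a metric of non-positive sectional curvature and $\pi_1(L)$ is left-orderable, then $Y\times\CC^2$ is overtwisted.
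\end{prp}
\begin{proof}
By Theorem \ref{thm:plastik} and Proposition \ref{prp:unwrap}, there is a $\delta>0$ such that $B\times D^*_\delta N$ embeds into $Y\times\CC^2$ for every compact domain $N$ in the universal cover $\widetilde L$. The exponential map $\RR^n\to\widetilde L$ is a diffeomorphism that does not decrease the lengths of vectors. Its cotangent lift therefore takes $D^*_\delta\RR^n$ into $D^*_\delta\widetilde L$. Moreover, any compact subset of $T^*\RR^n$ is taken into $D^*_\delta\RR^n$ by $(q,p)\mapsto(cq,p/c)$ for $c$ large. Both maps preserve $p\,dq$.

Consequently, every compact subset of $B\times T^*\RR^n$ embeds into $Y\times\CC^2$. One of these subsets contains a neighbourhood of an overtwisted disc, by Theorem \ref{thm:known}(2).
\end{proof}

Now let $Y$ be three-dimensional. The surface $L$ is disjoint from a translate of itself, and its normal bundle is $T^*L$. Thus $\chi(L)$ is even, and it vanishes when $L$ is orientable. This excludes $S^2$ and $\RR P^2$. Every other closed surface has a metric of non-positive curvature and a left-orderable fundamental group \cite{BRW}. The first part of Theorem \ref{thm:three} now follows from Proposition \ref{prp:curvature}.

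\subsection{The contactomorphism}

The second part is a special case of the next proposition. The proof follows Eliashberg's classification of contact structures on $\RR^3$ that are overtwisted at infinity \cite{Eliashberg:R3}.

\begin{prp}
\label{prp:classify}
Let $Y_0$ and $Y_1$ be the same closed connected manifold with two contact structures that are homotopic as almost contact structures. If $k\ge1$ and both $Y_i\times\CC^k$ are overtwisted, then these products are contactomorphic, and the manifolds $SY_i\times\CC^k$ are exact symplectomorphic.
\end{prp}
\begin{proof}
Let $\xi_0$ and $\xi_1$ be the two contact structures on the product $M$, and let $\xi_t$ be a homotopy of almost contact structures between them. Translations of $\CC^k$ lift to contactomorphisms, so both structures have overtwisted discs outside every compact set. Choose hypersurfaces $S_i=\{|w|=R_i\}\subset M$, with $R_1<R_2<\cdots$ tending to infinity, so that each component of their complement contains an overtwisted disc for $\xi_0$ and a disjoint one for $\xi_1$.

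Let $A_0$ be the union of the discs for $\xi_0$ and the $S_i$ with $i$ even. Let $A_1$ be the union of the discs for $\xi_1$ and the $S_i$ with $i$ odd. Pick $t\colon M\to[0,1]$ equal to $0$ near $A_0$ and to $1$ near $A_1$. By Theorem \ref{thm:known}(4), the almost contact structure $x\mapsto(\xi_{t(x)})_x$ is homotopic relative to $A_0\cup A_1$ to a contact structure $\xi$.

The structures $\xi$ and $\xi_0$ are homotopic relative to $A_0$. The even hypersurfaces cut $M$ into compact connected pieces, and on each piece $\xi$ and $\xi_0$ are isotopic relative to the boundary by Theorem \ref{thm:known}(4). These isotopies fit together to an isotopy of $M$. The odd hypersurfaces show in the same way that $\xi$ is isotopic to $\xi_1$. The resulting contactomorphism preserves coorientations, and so it lifts to an exact symplectomorphism of the symplectisations.
\end{proof}

This completes the proof of Theorem \ref{thm:three}. \qed

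\section{Proof of Theorem \ref{thm:all}}

\subsection{A loose unknot from an admissible Lagrangian}

Without the curvature assumption we can no longer use the exponential map. We show instead that the standard unknot is loose.

\begin{prp}
\label{prp:admissible}
Let $(Y,\alpha)$ be a connected contact manifold of dimension $2n-1$ with complete Reeb flow. If $SY$ contains an admissible closed exact Lagrangian $L$, then $Y\times\CC^{n+3}$ is overtwisted.
\end{prp}
\begin{proof}
Put $k=n+1$ and $m=n+k+1$. By Subsection \ref{sec:products}, the manifold in question is
$$M=(Y\times\CC^2)\times T^*\RR^k,\qquad\dim M=2m+1.$$
Let $\widehat L$ be the cover in the definition of admissibility. Give $P=\widehat L\times\RR^k$ the product of a lifted metric and the Euclidean one. By Theorem \ref{thm:plastik} and Proposition \ref{prp:unwrap}, there is a $\delta>0$ such that $B\times D^*_\delta K$ embeds into $M$ for every compact domain $K\subset P$.

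\emph{Step 1 (An isotopy in dimension three):} Let $B'=\{\rho\le9\pi/8,\ |z|\le1/2\}$. Choose a Legendrian segment $\eta\subset\operatorname{int}B\setminus D_{ot}$, with parameter $s\in[0,3]$, which lies in $\operatorname{int}B'$ for $s<1$ and outside $B'$ for $s>1$. Fix a thin standard neighbourhood of $\eta$ that is disjoint from $D_{ot}$. For $0<\epsilon\le\epsilon_0$, with $\epsilon_0$ small, let $a^\epsilon$ be the Legendrian arc in this neighbourhood whose front consists of the graphs of $\pm\epsilon s^{3/2}$. Fix also a closed ball $Q_0\subset P$.

We define a Legendrian isotopy $a^\epsilon_t$, $t\in[0,1]$, which starts at $a^\epsilon$ and is supported in $\operatorname{int}B'$. First deform the coefficient $\epsilon$ linearly to a positive function of $s$ that equals $\epsilon_0$ for $s\le1/2$ and $\epsilon$ for $s\ge3/4$, using a fixed cut-off function. The part $\{s<1/2\}$ of the arc is now independent of $\epsilon$. Then apply Lemma \ref{lma:zigzag} to this part, taking $O$ to be $\operatorname{int}B'$ with the portion $\{s\ge1/2\}$ of the standard neighbourhood removed.

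As a result, $a^\epsilon_1\times Q_0$ has a loose chart in $B'\times D^*_\delta Q_0$. The Hamiltonian $H_t=\alpha_{ot}(\partial_ta^\epsilon_t)$ satisfies $|H_t|\le A$, for a constant $A$ that does not depend on $\epsilon$.

Since $P$ is complete, there is a compactly supported $\chi\colon P\to[0,1]$ with $\chi=1$ on $Q_0$ and $|d\chi|<\delta/A$. Choose $Q\subset\operatorname{int}Q^+\subset P$, each the product of a compact connected domain in $\widehat L$ with a $k$-disc, such that $\operatorname{supp}\chi\subset\operatorname{int}Q$. Write $Q^+=N\times D^k$. We now fix an embedding of $B\times D^*_\delta K$ into $M$, for a neighbourhood $K$ of $Q^+$, and consider the subsets
$$\mathcal U=B'\times D^*_\delta Q,\qquad E=\eta\times Q^+,\qquad E_1=[2,3]\times Q^+\subset E.$$
Here $E$ is Legendrian, $E\cap\mathcal U=[0,1]\times Q$, and $E_1$ is disjoint from $\mathcal U$.

\emph{Step 2 (The formal data):} Let $\operatorname{Lag}(\xi)\to M$ be the bundle of Lagrangian planes in the contact distribution. We claim that the map $E_1\to\operatorname{Lag}(\xi)|_{M\setminus\mathcal U}$ given by the tangent planes is null-homotopic.

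Consider first the Legendrian $\Phi(\eta\times L)\subset SY\times S^3$ from Subsection \ref{sec:construction}. The formula for $\Phi$ gives a Legendrian immersion of $\eta\times L$ for every positive function $h$, once the constant $\epsilon$ in that formula is small. We may thus deform $h$ to the constant $1$, for which $\psi^t$ is the negative Reeb flow. Projection along the Reeb field identifies the contact distribution of $SY\times S^3$ with $T(SY)\oplus\ker\alpha_{st}$. For $h=1$, the tangent plane at $(s,q)\in\eta\times L$ is the sum of a translate of $T_qL$ and a line in $\ker\alpha_{st}$. This line, together with its base point, depends only on $(s,f(q))$, which ranges over a contractible set.

Now use the homotopy from Proposition \ref{prp:unwrap}. It shows that the tangent map of $E_1$ is homotopic to the pull-back of the tangent map of $L$, stabilised by a constant plane. This is null-homotopic in $\operatorname{Lag}(\xi)$ by admissibility, since $E_1\simeq N$ has homotopy dimension at most $n$ and $m=2n+2$ is in the stable range. Finally, $\mathcal U$ is a regular neighbourhood of a compact $n$-manifold, and $(n+1)+n<2m+1$. So the null-homotopy can be pushed off $\mathcal U$ by general position, which proves the claim.

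\emph{Step 3 (Extend $E$ to a Legendrian disc):} The null-homotopy induces a trivialisation of $TE_1$. For this trivialisation, the map from $E_1$ to the bundle of Lagrangian \emph{frames} over $M\setminus\mathcal U$ is null-homotopic. As $n<m-1$, we may assume that the trivialisation is the sum of $\partial_s$ and a trivialisation of $T(N\times D^k)$. By the Smale--Hirsch theorem, the latter is induced up to homotopy by an immersion $N\times D^k\to\RR^{m-1}$. Since $m-1=2n+1$, we can make this immersion injective on $N\times\{0\}$, and then turn it into an embedding by precomposing with a contraction of $D^k$.

View $\RR^{m-1}$ as a subset of $\partial D^m$ and extend over a collar. This embeds $E_1$ into $D^m$, with $E_1\cap\partial D^m=\{2\}\times Q^+$. By the choice of trivialisation, the Legendrian embedding of $E_1$ extends to a formal Legendrian immersion $D^m\to M\setminus\mathcal U$. The relative form of Gromov's h-principle for Legendrian immersions \cite{EM} gives a genuine extension $D^m\to M\setminus\mathcal U$.

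The manifold $\Delta=D^m\cup_{E_1}E$ is obtained from $D^m$ by attaching a collar along a part of the boundary. It is therefore a disc, once the corners are rounded. We have constructed a Legendrian immersion of $\Delta$ that is injective near $E$. Since $2m<\dim M$, a generic small perturbation away from $E$ makes it an embedding. The resulting disc satisfies $\Delta\cap\mathcal U=[0,1]\times Q$.

\emph{Step 4 (The double of $\Delta$ is loose):} Choose the standard neighbourhood of $\Delta$ to be the product neighbourhood near $[0,1]\times Q$, and choose $F=s$ there. For small $\epsilon$, the corresponding double $S$ is a standard Legendrian unknot by Subsection \ref{sec:loose}, and
$$S\cap\mathcal U=(a^\epsilon\cap B')\times Q.$$
Let $\nu$ be a parameter on the arc. Deform this part of $S$ by
$$(\nu,x)\mapsto\Big(a^\epsilon_{t\chi(x)}(\nu),\ x,\ -t\,H_{t\chi(x)}(\nu)\,d\chi_x\Big)\in B'\times T^*Q,\qquad t\in[0,1].$$
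These are embeddings on which $\alpha_{ot}+p\,dq$ vanishes. Since $A|d\chi|<\delta$, the deformation takes place in a compact subset of the interior of $\mathcal U$. It thus defines a Legendrian isotopy of $S$. At $t=1$ the unknot meets $B'\times D^*_\delta Q_0$ precisely in $(a^\epsilon_1\cap B')\times Q_0$, and hence it is loose. By Theorem \ref{thm:known}(1), $M$ is overtwisted.
\end{proof}

\subsection{The equivalences}

$(2)\Rightarrow(3)$: Tori are admissible.

$(3)\Rightarrow(1)$: Apply Proposition \ref{prp:admissible} to $Y\times\CC^k$, whose Reeb flow is complete and whose symplectisation is $SY\times\CC^k$.

$(1)\Rightarrow(4)$: Let $Y'$ be the overtwisted structure in the homotopy class of $Y$, which exists by \cite{BEM}. Take $k\ge1$ such that $Y\times\CC^k$ is overtwisted, and apply Proposition \ref{prp:classify}.

$(4)\Rightarrow(2)$: By Theorem \ref{thm:known}(1), $Y'\times\CC^k$ has an open subset $O\times\CC^j$, where $O$ is an overtwisted $\RR^3$. After increasing $k$ we may assume that $j$ is even. The symplectisation of $O$ contains an exact torus by Theorem \ref{thm:known}(3). Applying the two parts of Theorem \ref{thm:plastik} in turn, $j/2$ times, we obtain an exact torus in $S(O\times\CC^j)$. This is a contractible open subset of $SY'\times\CC^k$, so the torus is exact for every primitive of the symplectic form. Its image in $SY\times\CC^k$ is therefore exact. \qed

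\subsection{Proof of Corollary \ref{cor:general}}

We may assume that $X$ is connected. Let $\iota_s\colon L\to X$, $s\in[0,1]$, be a Hamiltonian isotopy that displaces an admissible closed exact Lagrangian. Write $\iota_s^*\lambda=df_s$. Then $\Lambda_s=(\iota_s,-f_s)$ is a Legendrian isotopy in $Y=X\times\RR$ with the contact form $\alpha=dz+\lambda$. Put $H_s=\alpha(\partial_s\Lambda_s)$.

Choose a figure-eight curve $(r(t),\zeta(t))$ in the half-plane $\{r>0\}$ with $\oint r\,d\zeta=0$. Choose $s\colon S^1\to[0,1]$ that is locally constant near $\{\zeta'=0\}$, and that equals $0$ and $1$, respectively, near the two preimages of the double point. For $c\gg0$, map $(q,t)\in L\times S^1$ to the point $(\tau,x,z)\in SY$ given by
$$e^\tau=r\Big(1+\frac{s'H_s(q)}{c\,\zeta'}\Big)^{-1},\qquad x=\iota_s(q),\qquad z=c\,\zeta-f_s(q).$$
The fraction is understood to be zero where $s'=0$. The form $e^\tau\alpha$ pulls back to the exact form $c\,r\,d\zeta$. In the coordinates $(e^\tau,x,z/c)$, these maps converge in $C^1$ to the embedding $(r,\iota_s(q),\zeta)$ as $c\to\infty$. For large $c$ we thus obtain an exact Lagrangian $L\times S^1\subset SY$.

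This Lagrangian is admissible. The cover $\widehat L\times\RR$ has left-orderable deck group, and it deformation retracts to a slice near which $s=0$. Along this slice the tangent planes are those of $\iota_0$, stabilised by a constant line. The Reeb flow of $Y$ is complete, so $Y$ is stably overtwisted by Proposition \ref{prp:admissible}. \qed

\begin{thebibliography}{MNPS13}

\bibitem[Ada16]{Adachi} J.~Adachi, \emph{Plastikstufe with toric core}, arXiv:1609.00837.

\bibitem[BEM15]{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[BRW05]{BRW} S.~Boyer, D.~Rolfsen and B.~Wiest, \emph{Orderable 3-manifold groups}, Ann. Inst. Fourier 55 (2005).

\bibitem[Can23]{Cant} D.~Cant, \emph{Remarks on the oscillation energy of Legendrian isotopies}, preprint, 2023.

\bibitem[CMP19]{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

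\bibitem[CN21]{CN} R.~Chiang and K.~Niederkr\"uger-Eid, \emph{An overtwisted convex hypersurface in higher dimensions}, arXiv:2105.02826.

\bibitem[Col97]{Colin} V.~Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris S\'er. I 324 (1997).

\bibitem[dPN26]{dPN} \'A.~del Pino and L.~Nakamura, \emph{The size of an overtwisted disk}, arXiv:2610.35755.

\bibitem[DR23]{DR} G.~Dimitroglou Rizell, \emph{Exact Lagrangians in four-dimensional symplectisations}, arXiv:2302.02749.

\bibitem[Eli92]{Eliashberg:Twenty} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem[Eli93]{Eliashberg:R3} Y.~Eliashberg, \emph{Classification of contact structures on $\RR^3$}, Internat. Math. Res. Notices (1993).

\bibitem[EM02]{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

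\bibitem[Far76]{Farrell} F.~T.~Farrell, \emph{Right-orderable deck transformation groups}, Rocky Mountain J. Math. 6 (1976).

\bibitem[Gir20]{Gironella} F.~Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. 376 (2020).

\bibitem[Gro85]{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[Hon00]{Honda} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem[Hua16]{Huang} Y.~Huang, \emph{On plastikstufe, bordered Legendrian open book and overtwisted contact structures}, arXiv:1607.08262.

\bibitem[MNPS13]{MNPS} E.~Murphy, K.~Niederkr\"uger, O.~Plamenevskaya and A.~I.~Stipsicz, \emph{Loose Legendrians and the plastikstufe}, Geom. Topol. 17 (2013).

\bibitem[Mul90]{Muller} M.-P.~Muller, \emph{Une structure symplectique sur $\RR^6$ avec une sph\`ere lagrangienne plong\'ee et un champ de Liouville complet}, Comment. Math. Helv. 65 (1990).

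\bibitem[Mur12]{Murphy:Loose} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem[Mur13]{Murphy:Closed} E.~Murphy, \emph{Closed exact Lagrangians in the symplectization of contact overtwisted disks}, arXiv:1304.6620.

\bibitem[Nie06]{Niederkrueger} K.~Niederkr\"uger, \emph{The plastikstufe -- a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. 6 (2006).

\bibitem[NP10]{NP} K.~Niederkr\"uger and F.~Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. 14 (2010).

\bibitem[SSZ23]{SSZ} W.~Schmaltz, S.~Suhr and K.~Zehmisch, \emph{Non-fillability of overtwisted contact manifolds via polyfolds}, Pure Appl. Math. Q. 19 (2023).

\end{thebibliography}

\end{document}
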